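\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\oX}{\overline{X}}
\newcommand{\om}{\overline{\m}}
\newcommand{\op}{\overline{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\RCD}{RCD}
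\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sharp volume thresholds for splitting]{Sharp volume growth thresholds for splitting under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cucinotta, Magnabosco and Semola proved that the universal cover of a noncollapsed $\RCD(0,n)$ space splits $\R^{n-2}$ if the fundamental group contains $\Z^{n-2}$. We show that this rigidity is governed by volume growth alone, and we find the sharp thresholds both for the cover and for the base, on arbitrary $\RCD(0,N)$ spaces. In particular, if the volume growth is $o(r^2)$, then the fundamental group is finitely generated and virtually $\Z^k$, and the universal cover splits $\R^k$. This answers several questions of Navarro, Pan and Zhu. Finite generation follows from an entropy inequality for the heat kernel, which bounds the dimension of blow-downs by the order of volume growth.
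\end{abstract}

\maketitle

\section{Introduction}

In 1971 J.~Cheeger and D.~Gromoll proved that the fundamental group of a closed manifold with $\Ric\ge0$ is virtually $\Z^k$ and that its universal cover splits a factor $\R^k$, see \cite{CG}. For open manifolds, finitely generated subgroups of $\pi_1$ still have polynomial growth and are virtually nilpotent, by work of J.~Milnor \cite{Milnor} and M.~Gromov \cite{Gromov}. However, each part of the compact picture can fail. P.~Nabonnand \cite{Nabonnand} found an example with $\Ric>0$ and $\pi_1\cong\Z$, and G.~Wei \cite{Wei} realized nonabelian torsion-free nilpotent groups. Infinitely generated fundamental groups were constructed by E.~Bru\`e, A.~Naber and D.~Semola \cite{BNS}, and recently in dimensions $4$ and $5$ by N.~Wu and Z.~Yan \cite{WY}. It is natural to ask how large the group, or how small the space, must be for the compact picture to survive.

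\subsection{Main results}

Our starting point is a theorem of A.~Cucinotta, M.~Magnabosco and Semola. It was known earlier for manifolds of bounded curvature by M.~T.~Anderson \cite{Anderson} and for $3$-manifolds by G.~Liu \cite{Liu}. The case of a universal cover with Euclidean volume growth is due independently to H.~Huang and X.-T.~Huang \cite{HH}.

\begin{theorem}[{\cite[Theorems 1.2 and 3.1]{CMS}}]\label{thm:CMS}
If $(X,\sd,\mathscr H^n)$ is $\RCD(0,n)$ and $\Z^{n-2}<\pi_1(X)$, then the universal cover of $X$ splits $\R^{n-2}$.
\end{theorem}

Below $1\le N<\infty$ is a real number, the reference measure is arbitrary, and $\Iso$ denotes the group of measure-preserving isometries. A finitely generated group has \emph{growth degree} $k$ if its word balls of radius $r$ have cardinality comparable to $r^k$.

\begin{definition}
The action of a discrete group $\Gamma<\Iso(\oX)$ is \emph{split} if, for some $k\ge0$, the group $\Gamma$ is virtually $\Z^k$ and $\oX\cong\R^k\times Z$ as a metric measure space, where $\Gamma$ acts diagonally, properly and cocompactly on $\R^k$, and with bounded orbits on $Z$.
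\end{definition}

Our first result removes the noncollapsing and commutativity assumptions from Theorem \ref{thm:CMS} and describes the whole fundamental group.

\begin{theorem}\label{thm:betti}
Let $(X,\sd,\m)$ be an $\RCD(0,N)$ space such that $\pi_1(X)$ has a finitely generated subgroup of growth degree at least $N-2$. Then $\pi_1(X)$ is finitely generated and its action on the universal cover is split.
\end{theorem}

We deduce it from two theorems in which the dimension plays no role. The first concerns the volume growth of the cover.

\begin{theorem}\label{thm:cover}
Let $(\oX,\overline\sd,\om)$ be an $\RCD(0,N)$ space and let $\Gamma<\Iso(\oX)$ be a finitely generated discrete group of growth degree $k$. If
\begin{equation}\label{eq:A}
\int_1^\infty\frac{t^{k+1}}{\om(B_t(\op))}\,dt=\infty
\end{equation}
for some $\op\in\oX$, then the action of $\Gamma$ is split.
\end{theorem}

\begin{remark}
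Condition \eqref{eq:A} comes from \cite[Theorem 3.5]{CMS}. There the splitting is proved for a closed group isomorphic to $\R^k$, provided that $\oX$ has essential dimension at most $k+1$. Theorem \ref{thm:cover} shows that neither the continuous symmetry nor the dimension bound is needed. It allows volume growth $r^{k+2}\log r$, and it fails for growth $r^{k+2}(\log r)^{1+\eps}$, see Example \ref{ex:log}.
\end{remark}

The second concerns the volume growth of the base, and assumes nothing about the group.

\begin{theorem}\label{thm:base}
Let $(X,\sd,\m)$ be an $\RCD(0,N)$ space with
\begin{equation}\label{eq:subquad}
\lim_{r\to\infty}\frac{\m(B_r(p))}{r^2}=0 .
\end{equation}
Then $\pi_1(X)$ is finitely generated and its action on the universal cover is split. If $\pi_1(X)$ is assumed to be finitely generated, the limit in \eqref{eq:subquad} can be replaced by a lower limit.
\end{theorem}

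\begin{remark}
Consider manifolds of \emph{linear} volume growth. For these, finite generation is due to C.~Sormani \cite{Sormani}, virtual abelianness to D.~Navarro, J.~Pan and X.~Zhu \cite{NPZ1}, and the splitting to Huang and Huang \cite{HH}. In \cite[Question 1.4]{NPZ1} it is asked whether growth $o(r^{1+\delta})$, with $\delta<1$, forces $\pi_1$ to be finitely generated, virtually abelian, and finite when $\Ric>0$. Theorem \ref{thm:base} answers all three parts affirmatively.

The closest earlier results are \cite[Theorems A and B]{NPZ2}, which assume sublinear diameter growth together with a stronger, relative form of \eqref{eq:subquad}. Both follow from Theorem \ref{thm:base}, which also shows that the example sought in \cite[Question 1.1]{NPZ2} does not exist.
\end{remark}

\begin{remark}
One cannot replace $o(r^2)$ by $O(r^2)$ in Theorem \ref{thm:base}, since Nabonnand's examples can have quadratic growth, see \cite[Remark 1.5]{NPZ1}. The threshold $N-2$ in Theorem \ref{thm:betti} is also optimal for noninteger $N$, see Example \ref{ex:half}.
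\end{remark}

Finite generation will follow from a general comparison between volume growth and the dimension of blow-downs.

\begin{theorem}\label{thm:dim}
Let $(X,\sd,\m)$ be a noncompact $\RCD(0,N)$ space. Suppose that $R_i\to\infty$ and that $(X,\sd/R_i,\m/\m(B_{R_i}(p)),p)$ converges to a space of essential dimension $k$. Then
\[
\liminf_{i\to\infty}\frac{\m(B_{R_i}(p))}{R_i^k}>0 .
\]
\end{theorem}

For the essential dimension, this settles a problem of Z.~Ye \cite[Problem 1.1]{Ye}, who studied it for manifolds that are conic at infinity.

\subsection{Discussion of the main ideas}

The argument of \cite{CMS} splits the blow-downs first and then returns to finite scales by a slicing theorem. We work at finite scales, and show that each homomorphism $\alpha:\Gamma\to\R$ is the translation part of a splitting function. The basic objects are $\alpha$-equivariant approximate solutions $u$ of the minimal surface equation. Their advantage over harmonic functions is that the field $V=\nabla u/\sqrt{1+|\nabla u|^2}$ is bounded, however fast $u$ grows.

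Under \eqref{eq:subquad} we use a form of Yano's integral formula. On a manifold, if $\dv V=0$, it reads
\[
\int\phi\,\big(\tr((\nabla V)^2)+\Ric(V,V)\big)=\int\Hess\phi(V,V).
\]
For our fields the left-hand side controls $\Hess u$. For a cut-off $\phi$ at scale $R$, the right-hand side is at most $C\m(B_R)/R^2$.

Under \eqref{eq:A} we let the solutions degenerate to a perimeter minimizing set in a cyclic cover. This follows the tradition of R.~Schoen and S.-T.~Yau \cite{SY}, Anderson and Liu. The second variation formula is replaced by the Laplacian comparison of N.~Gigli, A.~Mondino and Semola \cite{GMS}.

Theorem \ref{thm:dim} rests on an analogue, for the heat kernel, of the Blachman--Stam inequality \cite{Stam,Blachman}. It implies that a typical ball of radius $\sqrt{rR}$ in $B_R(p)$ has measure at least $c\sqrt{\m(B_r(p))\m(B_R(p))}$. If $B_R(p)$ looks $k$-dimensional, there is room for about $(R/r)^{k/2}$ such balls, which suggests $\m(B_R(p))\ge c(R/r)^k\m(B_r(p))$. Differentiating the Nash entropy in its base point is familiar from \cite{Bamler}, and heat kernel entropy was recently used for \emph{upper} volume bounds in \cite{Ge,Koirala}.

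\section{Preliminaries}

We assume familiarity with the basic theory of $\RCD(0,N)$ spaces, including the Bishop--Gromov and Poincar\'e inequalities and the essential dimension \cite{MN,BS}. Measures have full support, and integrals are taken with respect to the reference measure unless another one is displayed. For $BV$ functions we use compactness, lower semicontinuity and the coarea formula from \cite{Miranda}.

\subsection{Splittings and coverings}

By the splitting theorem \cite{Gigli13}, every $\RCD(0,N)$ space can be written as $\R^m\times Y$, where $Y$ is a point or an $\RCD(0,N-m)$ space without lines. Isometries preserve this decomposition. We call a function \emph{affine} if it is harmonic and the norm of its gradient is constant. A nonconstant affine function is a multiple of the first coordinate of a splitting $\R\times X'$, see \cite{Gigli13} and \cite[Lemma 1.21]{ABS}. So the affine functions are exactly the affine functions of the factor $\R^m$.

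Every $\RCD(0,N)$ space has a simply connected universal cover \cite{MW,Wang}. Since the $\RCD(0,N)$ condition is local \cite{EKS}, it passes to coverings and to quotients by free actions of discrete groups. For a regular covering $(\oX,\op)\to(X,p)$ with deck group $\Gamma$, set $\Gamma(r):=\{\gamma:\overline\sd(\op,\gamma\op)\le r\}$. Packing translates of a Dirichlet domain, as in \cite{Anderson}, gives
\begin{equation}\label{eq:count}
\#\Gamma(r)\,\m(B_r(p))\le\om(B_{2r}(\op)),\qquad
\om(B_r(\op))\le\#\Gamma(2r)\,\m(B_r(p)).
\end{equation}
A finitely generated discrete subgroup of $\Iso(\oX)$ has polynomial growth by Bishop--Gromov. Hence it has a torsion-free nilpotent subgroup of finite index \cite{Gromov}.

\subsection{Second order calculus}

We refer to \cite{Savare,Gigli18}. \emph{Test functions} are the bounded Lipschitz functions $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$. They form an algebra and are dense in $D(\Delta)$. Every $f\in D(\Delta)$ satisfies $\|\Hess f\|_{L^2}\le\|\Delta f\|_{L^2}$.

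By \cite[Lemma 3.1]{MN}, for each ball $B_R(p)$ there is a \emph{good cut-off}. This is a test function $0\le\phi\le1$, equal to $1$ on $B_R(p)$ and supported in $B_{2R}(p)$, with $R|\nabla\phi|+R^2|\Delta\phi|\le C(N)$. It follows that
\begin{equation}\label{eq:cutoff}
\int\big(|\Hess\phi|+|\nabla\phi|^2\big)\le C(N)\,\frac{\m(B_R(p))}{R^2}.
\end{equation}

If $u$ locally agrees with functions in $D(\Delta)$, we write
\[
A:=\Hess u,\qquad w:=\sqrt{1+|\nabla u|^2},\qquad V:=\nabla u/w .
\]
Then $w\in W^{1,2}_\loc$, $\nabla w=AV$ and $w\dv V=\Delta u-A(V,V)$. If $0\le\phi\in\Lip_c(X)$ and $\psi=\phi/w$ or $\psi=\phi/w^2$, then
\begin{equation}\label{eq:bochner}
\int\big(\psi|A|^2+A(\nabla u,\nabla\psi)\big)\le\int\Delta u\,\dv(\psi\nabla u).
\end{equation}
For test functions $u$, this is the improved Bochner inequality after an integration by parts. Once expanded, each term is linear or quadratic in $(A,\Delta u)$, with coefficients that are bounded continuous functions of $\nabla u$. So \eqref{eq:bochner} extends to $D(\Delta)$ by density, as do the chain rules. The local version follows by a partition of unity, because both sides are linear in $\phi$.

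\section{Equivariant almost minimal graphs}

In this section $\pi:\oX\to X$ is a regular covering of $\RCD(0,N)$ spaces with deck group $\Gamma$, and $\alpha:\Gamma\to\R$ is a homomorphism. A function $u$ on $\oX$ is \emph{$\alpha$-equivariant} if $u\circ\gamma=u+\alpha(\gamma)$ for all $\gamma\in\Gamma$. Let $\mathcal C_\alpha$ be the set of such functions that locally agree with functions in $D(\Delta)$. For $u\in\mathcal C_\alpha$, the objects $\nabla u$, $\Delta u$, $A$, $w$, $V$ descend to $X$, and \eqref{eq:bochner} holds on $X$.

We first construct approximate solutions. We use a Galerkin scheme, a method applied to quasilinear equations on $\RCD$ spaces in \cite{SV}.

\begin{lemma}\label{lem:exist}
For all $R,\delta>0$ there are functions $u^\lambda\in\mathcal C_{\lambda\alpha}$, $\lambda\in[0,1]$, depending continuously on $\lambda$ in $W^{1,2}_\loc$, such that $u^0=0$ and the associated fields satisfy $\|\dv V^\lambda\|_{L^2(B_R(p))}\le\delta$.
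\end{lemma}

\begin{proof}
Using products of good cut-offs, choose a locally finite partition of unity $\{\chi_i\}$ on $X$ by test functions supported in evenly covered balls $B_i$. Fix a sheet $\overline B_i$ over $B_i$ and set $a_i:=\alpha(\gamma)$ on $\gamma\overline B_i$. Then $u_0:=\sum_i a_i\,\chi_i\circ\pi$ is $\alpha$-equivariant and locally a test function.

Let $\phi$ be a good cut-off for $B_R(p)$. For $0<\eps<1$, let $f$ be the minimizer on $W^{1,2}(X)$ of
\[
J(f):=\int\phi\sqrt{1+|\lambda\nabla u_0+\nabla f|^2}+\frac\eps2\|f\|_{W^{1,2}}^2 .
\]
Since $J$ is strongly convex, $f$ depends continuously on $\lambda$. It vanishes for $\lambda=0$. Let $f_j$ be the minimizer on the range of the spectral projection $1_{[0,j]}(-\Delta)$. Then $f_j\to f$ in $W^{1,2}$, and $J(f_j)\le J(0)$ gives $\|f_j\|_{W^{1,2}}\le C\eps^{-1/2}$. Here $C$ is independent of $\eps$, $j$ and $\lambda$.

Put $u:=\lambda u_0+f_j\circ\pi$. By \eqref{eq:bochner} with $\psi=\phi/w$,
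\[
\int\Delta u\,\dv(\phi V)\ge\int\frac\phi w\big(|A|^2-|AV|^2\big)+\int\nabla w\cdot\nabla\phi\ge-\int w\Delta\phi .
\]
The function $-\Delta f_j$ is an admissible variation of $f_j$. Therefore
\[
\eps\int(\Delta f_j)^2\le-\int\dv(\phi V)\,(\Delta u-\lambda\Delta u_0)
\le\int w|\Delta\phi|+\int\phi|\nabla\Delta u_0|\le C\eps^{-1/2}.
\]
Letting $j\to\infty$, we get $f\in D(\Delta)$ and $\|\eps\Delta f\|_{L^2}\le C\eps^{1/4}$. Set $u^\lambda:=\lambda u_0+f\circ\pi$. The Euler--Lagrange equation of $J$ is $\dv(\phi V^\lambda)=\eps(f-\Delta f)$, so it suffices to take $\eps$ small.
\end{proof}

\begin{lemma}\label{lem:hess}
For every $u\in\mathcal C_\alpha$ and $R>0$,
\[
\int_{B_R(p)}\frac{|A|^2}{w^6}\le C(N)\frac{\m(B_R(p))}{R^2}+2\int_{B_{2R}(p)}(\dv V)^2 .
\]
\end{lemma}

\begin{proof}
Let $\phi$ be a good cut-off for $B_R(p)$. Set $\sigma:=A(V,V)$ and $g:=V\cdot\nabla\phi$. We use \eqref{eq:bochner} with $\psi=\phi/w^2$, for which $\nabla\psi=w^{-2}\nabla\phi-2\phi w^{-3}AV$. Substituting $\Delta u=w\dv V+\sigma$ gives
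\[
\int\frac\phi{w^2}\big(|A|^2-2|AV|^2+\sigma^2\big)
\le\int\Big(\phi(\dv V)^2+g\dv V-\frac{AV-\sigma V}w\cdot\nabla\phi\Big).
\]
By the chain rule $g\in W^{1,2}$, and
\[
V\cdot\nabla g=\Hess\phi(V,V)+\frac{AV-\sigma V}w\cdot\nabla\phi .
\]
Since $\int V\cdot\nabla g=-\int g\dv V$, the right-hand side of the inequality equals
\[
\int\big(\phi(\dv V)^2+2g\dv V+\Hess\phi(V,V)\big).
\]
This has the required upper bound, by \eqref{eq:cutoff} and $|V|\le1$. For the left-hand side, put $Q:=\mathrm{Id}-V\otimes V\ge w^{-2}\mathrm{Id}$. Then
\[
|A|^2-2|AV|^2+\sigma^2=|Q^{1/2}AQ^{1/2}|^2\ge w^{-4}|A|^2 .\qedhere
\]
\end{proof}

\section{First Betti number rigidity}

Here we prove Theorem \ref{thm:cover} and the splitting part of Theorem \ref{thm:base}. Both will be derived from the following statement. On a manifold it says that the cohomology class $\alpha$ contains a parallel form.

\begin{proposition}\label{prop:affine}
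Let $\oX\to X$ be a regular covering of $\RCD(0,N)$ spaces with deck group $\Gamma$. Assume one of the following:
\begin{itemize}
\item[i)] $\liminf_{r\to\infty}\m(B_r(p))/r^2=0$;
\item[ii)] $\Gamma\cong\Z$ and $\int_1^\infty t^2/\om(B_t(\op))\,dt=\infty$.
\end{itemize}
Then for every homomorphism $\alpha:\Gamma\to\R$ there is an $\alpha$-equivariant affine function on $\oX$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:affine}: subquadratic base}

Removing the Euclidean factor of $X$ from both spaces preserves $\Gamma$ and condition i). So we may assume that $X$ contains no line.

\medskip
\textbf{Step 1: choice of the approximate solutions.}
Choose $R_j\to\infty$ with $\m(B_{R_j}(p))/R_j^2\to0$, and apply Lemma \ref{lem:exist} with $R=2R_j$ and $\delta=1/j$. The average of $(1+|\nabla u^\lambda|^2)^{-1}$ over $B_1(p)$ is continuous in $\lambda$ and equals $1$ at $\lambda=0$. Let $\lambda_j$ be the first value at which it equals $1/2$, or $\lambda_j:=1$ if there is none. Let $u_j$ be $u^{\lambda_j}$ minus a median over $B_1(\op)$, and put
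\[
q_j:=w_j^{-2}=1-|V_j|^2 .
\]
We have $|\nabla q_j|\le2|A_j|/w_j^3$, which tends to $0$ in $L^2_\loc$ by Lemma \ref{lem:hess}. Along a subsequence, $\lambda_j\to\lambda\in[0,1]$, and $q_j$ converges in $W^{1,2}_\loc$ to a constant $q\in[1/2,1]$. Moreover
\begin{equation}\label{eq:lambda}
\lambda<1\quad\Longrightarrow\quad q=1/2 .
\end{equation}

\textbf{Step 2: the gradients do not concentrate.}
From now on we work on $\oX$. Fix an integer $\ell\ge1$ and let $v_j:=\max\{-\ell,\min\{u_j,\ell\}\}$. The functions $\zeta_j:=(1-3q_j)_+$ tend to $0$ in $W^{1,2}_\loc$, and $\dv V_j\to0$ in $L^2_\loc$. Hence, for $0\le\eta\in\Lip_c(\oX)$,
\[
\int\eta\zeta_j|V_j||\nabla v_j|=\int\eta\zeta_jV_j\cdot\nabla v_j=-\int v_j\dv(\eta\zeta_jV_j)\longrightarrow0 .
\]
On $\{q_j\le1/4\}$ we have $\zeta_j|V_j|\ge1/8$. So the restriction of $\nabla v_j$ to this set tends to $0$ in $L^1_\loc$. Outside this set $w_j\le2$, and $w_j\to q^{-1/2}$ locally in measure. Thus
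\begin{equation}\label{eq:grad}
\nabla v_j-q^{-1/2}1_{\{|u_j|<\ell\}}V_j\longrightarrow0\quad\text{in }L^1_\loc .
\end{equation}

\textbf{Step 3: the limit is affine.}
Let $L:=\sqrt{(1-q)/q}\le1$. By \eqref{eq:grad} and a diagonal argument, we may assume that for each $\ell$ the functions $v_j$ converge almost everywhere to some $v^\ell$ with $|Dv^\ell|\le L\,\om$. By the Poincar\'e inequality, $v^\ell$ is $C(N)$-Lipschitz. It vanishes somewhere in $B_1(\op)$, where it has median $0$. So on any given ball, $|v^\ell|<\ell$ for large $\ell$. It follows that $u_j$ converges almost everywhere to a Lipschitz function $u$, which is $\lambda\alpha$-equivariant.

Let $\eta$ be a compactly supported test function, and take $\ell>|u|$ on its support. There the indicator in \eqref{eq:grad} can be dropped. Using $\dv V_j\to0$, we find
\begin{align*}
\int u\Delta\eta&=-q^{-1/2}\lim_j\int V_j\cdot\nabla\eta=0,\\
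\frac12\int u^2\Delta\eta&=-q^{-1/2}\lim_j\int v_jV_j\cdot\nabla\eta
=q^{-1/2}\lim_j\int\eta V_j\cdot\nabla v_j=L^2\int\eta .
\end{align*}
Hence $u$ is harmonic and $|\nabla u|=L$.

If $\lambda=0$, then $L=1$ by \eqref{eq:lambda}, and $u$ descends to a nonconstant affine function on $X$. This is impossible, as $X$ contains no line. So $\lambda>0$, and $u/\lambda$ is the required function.\qed

\subsection{Proof of Proposition \ref{prop:affine}: cyclic covers}

By a \emph{minimizer} we mean a set $E$ of locally finite perimeter that minimizes the perimeter under all compactly supported modifications, and such that both $E$ and its complement have positive measure.

\begin{lemma}\label{lem:min}
If an $\RCD(0,N)$ space $\oX$ admits a discrete group $\langle\gamma\rangle\cong\Z$ in $\Iso(\oX)$, then it contains a minimizer.
\end{lemma}

\begin{proof}
The action is free. Lemma \ref{lem:exist} gives functions $u_j$ with $u_j\circ\gamma=u_j+j$ and $\dv V_j\to0$ in $L^2_\loc$. Normalize $u_j$ to have median $0$ on $B:=B_1(\op)$, and let $v_j:=\max\{0,\min\{u_j/j,1\}\}$. Since $V_j\cdot\nabla u_j\ge|\nabla u_j|-1$, for $0\le\eta\in\Lip_c(\oX)$ we have
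\[
\int\eta|\nabla v_j|\le-\int v_jV_j\cdot\nabla\eta+o(1).
\]
Along a subsequence, $v_j\to v$ almost everywhere and $V_j\rightharpoonup W$ in $L^2_\loc$. Then $|W|\le1$, $\dv W=0$, and $\int\eta\,d|Dv|\le-\int vW\cdot\nabla\eta$.

On the other hand, approximation by Lipschitz functions shows that every set $E$ of locally finite perimeter satisfies
\begin{equation}\label{eq:calib}
-\int_EW\cdot\nabla\eta\le\int\eta\,d\Per(E).
\end{equation}
Take cut-offs $\eta_l$ equal to $1$ on $B_l(\op)$, $l\in\mathbb N$. By the coarea formula, for almost every $t\in(0,1)$ the set $E=\{v>t\}$ gives equality in \eqref{eq:calib} for all $\eta_l$. The left-hand side does not change when $E$ is modified inside $B_l(\op)$, so $E$ minimizes the perimeter. Finally, $v=0$ on at least half of $B$, and $v=1$ on at least half of $\gamma B$.
\end{proof}

The next statement goes back to Anderson \cite{Anderson}, for manifolds with bounded curvature and cubic growth. See \cite{CuMo,CuMa} for closely related results; an exponential of the distance and a parabolic weighted measure are also used in \cite{CuMo}. We include a proof in the generality we need.

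\begin{proposition}\label{prop:min}
Let $(X,\sd,\m)$ be an $\RCD(0,N)$ space that contains a minimizer. If $\int_1^\infty t^2/\m(B_t(p))\,dt=\infty$, then $X$ contains a line.
\end{proposition}

\begin{proof}
Let $E$ be the minimizer and $\Per$ its perimeter measure. By the density estimates of \cite{KKLS}, we may choose $E$ closed, with $\m(\partial E)=0$ and
\begin{equation}\label{eq:dens}
\m(E\cap B_r(x))\ge c(N)\,\m(B_r(x))\qquad\text{for all }x\in E,\ r>0 .
\end{equation}
With $F:=X\setminus E$, the same holds for the minimizer $\overline F$. Let $d:=\sd(\cdot,E)$. By \cite[Theorem 5.2]{GMS}, $\Delta d\le0$ on $F$ in the sense of distributions. Define
\[
\Lambda(\psi):=\int\psi\,d\Per+\int_F\nabla d\cdot\nabla\psi,\qquad\psi\in\Lip_c(X).
\]

\textbf{Step 1: $\Lambda(\psi)\ge0$ if $\psi\ge0$.}
Let $P_t$ be the heat flow and $g_t:=P_t(\eta1_F)$, where $\eta$ is a cut-off equal to $1$ near the support of $\psi$. The $L^1$ Bakry--\'Emery estimate \cite{Savare} gives
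\[
\limsup_{t\to0}\int\psi|\nabla g_t|\le\int\psi\,d\Per .
\]
By \eqref{eq:dens} and the Gaussian lower bound \cite{JLZ}, there is $c\in(0,1/2)$ such that $g_t\le1-2c$ on $E$ for all $t$. Define $h_t$ by $g_t=\min\{g_t,1-c\}+ch_t$. The gradients of the two summands live on disjoint sets. Near the support of $\psi$, the summands converge in $L^1$ to $(1-c)1_F$ and $c1_F$. Lower semicontinuity for the first one therefore gives
\[
\limsup_{t\to0}\int\psi|\nabla h_t|\le\int\psi\,d\Per .
\]
Since $\psi h_t\in\Lip_c(F)$, we have
\[
0\le\int\nabla d\cdot\nabla(\psi h_t)\le\int h_t\nabla d\cdot\nabla\psi+\int\psi|\nabla h_t|,
\]
and we let $t\to0$.

\medskip
\textbf{Step 2: a stability inequality.}
For $0\le\psi\le1$, the superlevel sets of $(1-\psi)1_F$ are competitors for $F$. The coarea formula and the Leibniz rule give
\begin{equation}\label{eq:compare}
\int\psi\,d\Per\le\int_F|\nabla\psi| ,
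\end{equation}
and by homogeneity this holds for all $\psi\ge0$. Take $\psi=e^{-d}\phi^2$ with $0\le\phi\in\Lip_c(X)$. Then $\nabla\psi=e^{-d}\phi\,\xi$, where $\xi:=2\nabla\phi-\phi\nabla d$. On $F$ we have $|\nabla d|=1$, so
\[
\phi|\xi|+\phi\,\xi\cdot\nabla d\le\tfrac12(\phi^2+|\xi|^2)+\phi\,\xi\cdot\nabla d=\tfrac12|\xi+\phi\nabla d|^2=2|\nabla\phi|^2 .
\]
Writing $\nu:=e^{-d}1_F\m$, we conclude that
\begin{equation}\label{eq:stab}
\Lambda(e^{-d}\phi^2)\le2\int|\nabla\phi|^2\,d\nu .
\end{equation}

\textbf{Step 3: $\Lambda=0$.}
From $\Lambda(e^{-d}\phi)\ge0$ and \eqref{eq:compare} we get
\[
\int\phi\,d\nu\le\int\phi\,d\Per+\int|\nabla\phi|\,d\nu\le2\int|\nabla\phi| .
\]
Hence $\nu(B_r(p))\le C\m(B_r(p))/r$. By the growth assumption, the numbers $a_i:=4^i/\nu(B_{2^{i+1}}(p))$ have infinite sum.

Given large $l<l'$, put $\Sigma:=\sum_{i=l}^{l'}a_i$. Let $\phi$ be the radial function that equals $1$ on $B_{2^l}(p)$ and decreases linearly by $a_i/\Sigma$ between the radii $2^i$ and $2^{i+1}$, for $l\le i\le l'$. Then $\int|\nabla\phi|^2d\nu\le1/\Sigma$, which tends to $0$ as $l'\to\infty$. Any $\psi\ge0$ supported in $B_{2^l}(p)$ is bounded by a fixed multiple of $e^{-d}\phi^2$. So Step 1 and \eqref{eq:stab} give $\Lambda(\psi)=0$.

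We have shown that $\Delta d=\Per$ on $X$. Likewise $\Delta\sd(\cdot,\overline F)=\Per$. The difference of the two distance functions is harmonic with unit gradient, so $X$ splits a line.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:affine} under assumption ii)]
Write $\oX=\R^m\times Y$, where $Y$ contains no line, and let $(\gamma_1,\gamma_2)$ be a generator of $\Gamma$. Suppose that $\gamma_1$ has a fixed point. Then $\gamma_2$ generates a discrete copy of $\Z$ in $\Iso(Y)$. The growth assumption passes to $Y$, so $Y$ contains a line by Lemma \ref{lem:min} and Proposition \ref{prop:min}. This is a contradiction.

Thus $\gamma_1x=Ox+b$ has no fixed point. This means that the orthogonal projection $b_0$ of $b$ on $\ker(O-\mathrm{Id})$ is nonzero. The affine function $\langle x,b_0\rangle/|b_0|^2$ increases by $1$ under the generator, so a multiple of it is $\alpha$-equivariant.
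\end{proof}

\subsection{Proof of Theorem \ref{thm:cover}}

We need a standard fact about nilpotent groups of isometries.

\begin{lemma}\label{lem:nil}
Let a finitely generated nilpotent group $\Gamma$ act isometrically, with unbounded orbits, on a proper metric space $(Y,y)$. Then there is a nonzero homomorphism $\alpha:\Gamma\to\R$ that is bounded on $\{\gamma:\sd(y,\gamma y)\le r\}$ for each $r$.
\end{lemma}

\begin{proof}
The closure $G$ of the image of $\Gamma$ in the isometry group is locally compact and nilpotent, and it acts properly. It suffices to find a nonzero continuous homomorphism $G\to\R$. We show that if a locally compact nilpotent group $G$ has none, then all its cyclic subgroups are relatively compact. Since $\Gamma$ is a product of finitely many cyclic subgroups, its orbits would then be bounded.

Suppose first that $G$ is abelian. Each element lies in an open subgroup isomorphic to $\R^a\times\Z^b\times K$ with $K$ compact \cite[Theorem 9.8]{HR}. Homomorphisms to $\R$ extend continuously from open subgroups, so $a=b=0$.

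In general we use induction on the step. Let $C$ be the closure of the last nontrivial term of the lower central series. For $h$ in the preceding term, $g\mapsto[g,h]$ is a continuous homomorphism $G\to C$. Hence every continuous homomorphism $C\to\R$ vanishes. Given $g\in G$, the group $B:=\overline{\langle g,C\rangle}$ is abelian, and $B/C$ is compact by induction. So $B$ has no nonzero continuous homomorphism to $\R$, and the abelian case applies.
\end{proof}

The following proposition contains Theorem \ref{thm:cover}.

\begin{proposition}\label{prop:split}
Let $\oX$ be an $\RCD(0,N)$ space and $\Gamma<\Iso(\oX)$ a finitely generated discrete group of growth degree $k$. The action is split if either \eqref{eq:A} holds or
\begin{equation}\label{eq:B}
\liminf_{r\to\infty}\frac{\om(B_r(\op))}{r^2\,\#\Gamma(r)}=0 .
\end{equation}
\end{proposition}

\begin{proof}
Write $\oX=\R^m\times Y$, where $Y$ contains no line. It is enough to show that $\Gamma$ has bounded orbits on $Y$. Indeed, $\Gamma$ then acts properly on $\R^m$. By Bieberbach's theorem it is virtually abelian and acts cocompactly on an invariant affine subspace, which gives the splitting.

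Both hypotheses pass to subgroups of finite index. So we may assume that $\Gamma$ is torsion-free and nilpotent. In particular, it acts freely.

\medskip
\textbf{Step 1: every homomorphism $\alpha:\Gamma\to\R$ admits an $\alpha$-equivariant affine function.}
By \eqref{eq:count} and doubling, \eqref{eq:B} is equivalent to condition i) of Proposition \ref{prop:affine} for $\oX/\Gamma$. So assume \eqref{eq:A}. By linearity we may suppose that $\alpha(\Gamma)=\Z$. Let $K:=\ker\alpha$.

On the word ball of radius $r$, the map $\alpha$ takes at most $Cr$ values. Hence one of its fibres contains at least $cr^{k-1}$ elements of that ball. Translating them into $K$ shows that $\#K(r)\ge cr^{k-1}$ for $r\ge1$, with a smaller $c>0$. By \eqref{eq:count}, the ball of radius $r$ in $\oX/K$ has measure at most $Cr^{1-k}\om(B_r(\op))$. So condition ii) holds for the covering $\oX/K\to\oX/\Gamma$, and we lift the resulting function.

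\medskip
\textbf{Step 2: induction on $m$.}
Suppose that the orbits on $Y$ are unbounded. Take $\alpha$ from Lemma \ref{lem:nil} and the corresponding affine function from Step 1. It is nonconstant, which is already absurd if $m=0$.

If $m\ge1$, it gives a splitting $\oX=\R\times X'$ with $X'=\R^{m-1}\times Y$, in which
\[
\gamma(t,x')=(t+c\,\alpha(\gamma),\gamma x')
\]
for a constant $c$. A bound on the displacement of $\gamma$ in $X'$ bounds $\alpha(\gamma)$, and hence the displacement in $\oX$. Therefore $\Gamma$ acts properly, and so freely, on $X'$.

Passing from $\oX$ to $X'$ decreases the measure of large balls and does not decrease $\#\Gamma(r)$. So \eqref{eq:A} and \eqref{eq:B} are preserved. The action on $Y$ has not changed, and the inductive hypothesis says that its orbits are bounded. This is a contradiction.
\end{proof}

\section{Volume growth and the dimension of blow-downs}

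This section is devoted to Theorem \ref{thm:dim} and does not use the previous two. The space $X$ is noncompact, and constants depend only on $N$ unless otherwise indicated.

\subsection{An entropy inequality}

Let $H_t(x,y)$ be the heat kernel. By \cite{Sturm,JLZ}, for each $\eps\in(0,1)$,
\begin{equation}\label{eq:gauss}
\begin{aligned}
\m(B_{\sqrt t}(x))\,H_t(x,y)&\ge C_\eps^{-1}e^{-\sd(x,y)^2/((4-\eps)t)},\\
\m(B_{\sqrt t}(x))\big(H_t+\sqrt t|\nabla H_t|+t|\partial_tH_t|\big)(x,y)&\le C_\eps e^{-\sd(x,y)^2/((4+\eps)t)} .
\end{aligned}
\end{equation}
Call a locally Lipschitz function \emph{tame} if it and its gradient are $O(e^{\eps\sd(p,\cdot)^2})$ for every $\eps>0$. By \eqref{eq:gauss}, $\log H_t(x,\cdot)$ is tame, $P_t$ preserves tameness, and tame functions can be integrated by parts against the heat kernel. Using cut-offs, the pointwise Bakry--\'Emery estimate \cite{AGS} extends to tame $f$:
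\begin{equation}\label{eq:BE}
\lip(P_tf)^2(x)\le P_t(|\nabla f|^2)(x)\qquad\text{for every }x\in X .
\end{equation}

Define the entropy and the Fisher information by
\[
\cN_t(x):=-\int H_t(x,\cdot)\log H_t(x,\cdot),\qquad
I_t(x):=\partial_t\cN_t(x)=\int\frac{|\nabla H_t(x,\cdot)|^2}{H_t(x,\cdot)} .
\]
Again by \eqref{eq:gauss}, $\cN_t$ is tame and
\begin{equation}\label{eq:NV}
|\cN_t(x)-\log\m(B_{\sqrt t}(x))|\le C,\qquad0<I_t(x)\le C/t .
\end{equation}
Fix $p\in X$ and set
\[
I(t):=I_t(p),\qquad\cE(s,\tau):=P_s\cN_\tau(p),\qquad S(s,\tau):=\cN_{s+\tau}(p)-\cE(s,\tau).
\]
The functions $\cE$ and $S$ are $C^1$ on $(0,\infty)^2$ by dominated convergence. The function $S$ is the mutual information between the positions at times $s$ and $s+\tau$ of Brownian motion started at $p$.

\begin{proposition}\label{prop:stam}
The function $I$ is nonincreasing, $-C/\tau\le\partial_\tau S\le0$, and
\begin{equation}\label{eq:stam}
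(\partial_sS)^2\le|\partial_\tau S|\,\big(I(s)-I(s+\tau)\big).
\end{equation}
\end{proposition}

If $\cN_\tau$ is constant in space, \eqref{eq:stam} reduces to Stam's inequality $1/I(s+\tau)\ge1/I(s)+1/I(\tau)$. On Euclidean space it is an equality.

\begin{proof}
Let $t:=s+\tau$, $h:=\log H_t(p,\cdot)$ and $\lambda\in\R$. Consider
\[
G:=\cN_\tau+\lambda P_\tau h,\qquad f_x:=\lambda h-\log H_\tau(x,\cdot).
\]
Relative entropy is nonnegative, so $G\le P_\tau f_x$ on $X$, with equality at $x$. Hence the ascending slope of $G$ at $x$ is at most $\lip(P_\tau f_x)(x)$. The ascending slope of a locally Lipschitz function is an upper gradient. So \eqref{eq:BE} gives, for almost every $x$,
\[
|\nabla G|^2(x)\le P_\tau(|\nabla f_x|^2)(x)
=\lambda^2P_\tau(|\nabla h|^2)(x)+2\lambda\int h\,\partial_\tau H_\tau(x,\cdot)+I_\tau(x).
\]
We integrate against $H_s(p,\cdot)$. The semigroup law and the identity $\int h\,\partial_tH_t(p,\cdot)=-I(t)$ give
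\[
\int|\nabla G|^2H_s(p,\cdot)\le(\lambda^2-2\lambda)I(t)+\partial_\tau\cE=(\lambda-1)^2I(t)-\partial_\tau S .
\]
In the same way,
\[
\int\nabla G\cdot\nabla H_s(p,\cdot)=-\int G\,\partial_sH_s(p,\cdot)=\lambda I(t)-\partial_s\cE=(\lambda-1)I(t)+\partial_sS .
\]
Put $\mu:=\lambda-1$. By the Cauchy--Schwarz inequality,
\[
\big(\mu I(t)+\partial_sS\big)^2\le I(s)\big(\mu^2I(t)-\partial_\tau S\big)\qquad\text{for all }\mu\in\R .
\]
The leading coefficient in $\mu$ gives $I(t)\le I(s)$. The value $\mu=0$ gives $\partial_\tau S\le0$. The discriminant gives \eqref{eq:stam}. Finally, $-\partial_\tau S\le P_sI_\tau(p)\le C/\tau$.
\end{proof}

\begin{corollary}\label{cor:mean}
For all $p\in X$ and $0<r\le R$,
\[
\log\m(B_r(p))+\log\m(B_R(p))\le C+2\int\log\m(B_{\sqrt{rR}}(y))\,H_{R^2}(p,y)\,d\m(y).
\]
\end{corollary}

\begin{proof}
By scaling we may take $r=1$. Put $T:=R^2$. By \eqref{eq:stam} and Young's inequality,
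\[
\frac d{ds}S(s,\sqrt s)=\partial_sS-\frac{|\partial_\tau S|}{2\sqrt s}\le\frac{\sqrt s}2\big(I(s)-I(s+\sqrt s)\big).
\]
The substitution $\sigma=s+\sqrt s$ satisfies $\sqrt s\,ds\ge(\sqrt s-\frac12)\,d\sigma\ge(\sqrt\sigma-1)\,d\sigma$. Hence
\[
\int_1^T\sqrt s\,I(s+\sqrt s)\,ds\ge\int_1^T(\sqrt\sigma-1)I(\sigma)\,d\sigma-C .
\]
Also $S(1,1)\le C$, by \eqref{eq:NV} and Bishop--Gromov. Therefore
\[
\cN_T(p)-\cE(T,\sqrt T)\le S(T,\sqrt T)\le C+\frac12\int_1^TI=C+\frac{\cN_T(p)-\cN_1(p)}2 .
\]
By \eqref{eq:NV}, this is the assertion.
\end{proof}

\begin{corollary}\label{cor:lip}
The function $P_1\cN_\tau$ is $C$-Lipschitz, uniformly in $\tau>0$.
\end{corollary}

\begin{proof}
Since $I$ is positive and nonincreasing,
\[
\int_T^{3T}\big(I(s)-I(s+\tau)\big)\,ds\le\tau I(T)\le C\tau/T .
\]
Proposition \ref{prop:stam} and the Cauchy--Schwarz inequality give $\int_T^{3T}|\partial_sS|\,ds\le C$. As $\partial_s\cE=I(s+\tau)-\partial_sS$ and $p$ is arbitrary, we obtain
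\[
\|P_{3T}\cN_\tau-P_T\cN_\tau\|_\infty\le C .
\]
Applying $P_T$ and using \eqref{eq:gauss}, we see that $P_{4T}\cN_\tau-P_{2T}\cN_\tau$ is $CT^{-1/2}$-Lipschitz. Summing over dyadic $T$ shows that $P_{2^j}\cN_\tau-P_1\cN_\tau$ is $C$-Lipschitz for every $j\ge1$.

For fixed $\tau$, the function $|\cN_\tau|$ grows at most logarithmically. So $|\nabla P_T\cN_\tau|\to0$ locally uniformly as $T\to\infty$, by \eqref{eq:gauss}. Letting $j\to\infty$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dim}}

Recall that an \emph{$\eps$-splitting map} $\xi:B\to\R^k$ on a ball $B$ is harmonic and $C(N)$-Lipschitz, and that its Gram matrix $\mathsf G:=(\nabla\xi_a\cdot\nabla\xi_b)$ satisfies $\fint_B|\mathsf G-\mathrm{Id}|\le\eps$. These are the only properties we use.

\begin{proposition}\label{prop:upper}
There are $L\ge1$ and $\eps,C>0$, depending only on $N$, with the following property. Suppose that $1\le k\le N$ and that there is an $\eps$-splitting map $\xi:B_{2L}(q)\to\R^k$. Then
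\[
\m(B_\rho(x))\le e^{C(1+\sd(q,x))}\rho^k\,\m(B_1(q))\qquad\text{for all }x\in X,\ 0<\rho\le1 .
\]
\end{proposition}

\begin{proof}
Normalize $\m(B_1(q))=1$. Set
\[
\mu:=H_1(q,\cdot)\m,\qquad\delta_\rho(x):=\log\frac{\m(B_\rho(x))}{\rho^k},\qquad D(\rho):=\int\delta_\rho\,d\mu .
\]

\textbf{Step 1: a bound at most points.}
We claim that, for suitable $L$, $\eps$ and $M>0$,
\begin{equation}\label{eq:good}
\mu(\{\delta_\rho>M\})\le1/4\qquad\text{for each }\rho\in(0,1].
\end{equation}
The argument is that of Krylov's estimate \cite[Chapter 2]{Krylov}.

Let $\Omega:=\{\delta_\rho>M\}\cap B_L(q)$, which we may assume nonempty. A maximal $2\rho$-separated subset of $\Omega$ has at most $C(L)e^{-M}\rho^{-k}$ points. So the $\rho$-neighbourhood $U$ of $\xi(\Omega)$ has Lebesgue measure at most $C(L)e^{-M}$.

Consider the optimal transport from $U$ to the centred ball of equal volume. Its Brenier potential is a convex function on $\R^k$ with Lipschitz constant at most $C(L)e^{-M/k}$. Its Alexandrov Hessian has determinant $1$ almost everywhere in $U$, see \cite{McCann}. So its distributional Laplacian is at least $k$ in $U$. Mollifying at scale $\rho$, we obtain a smooth convex function $\Phi$ with the same Lipschitz bound and with $\Delta\Phi\ge1$ on $\xi(\Omega)$.

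Since $\xi$ is harmonic, $\Delta(\Phi\circ\xi)=\tr(D^2\Phi(\xi)\,\mathsf G)$. This is nonnegative, and it is at least $1/2$ on $\Omega':=\Omega\cap\{\mathsf G\ge\frac12\mathrm{Id}\}$. Testing with a cut-off $\eta$ for $B_L(q)$ gives
\[
\m(\Omega')\le-2\int\nabla\eta\cdot\nabla(\Phi\circ\xi)\le C(L)e^{-M/k}.
\]
Moreover $\m(\Omega\setminus\Omega')\le C(L)\eps$ and $\mu\le C\m$. Thus
\[
\mu(\{\delta_\rho>M\})\le\mu(X\setminus B_L(q))+C(L)\big(\eps+e^{-M/k}\big).
\]
We obtain \eqref{eq:good} by choosing first $L$, using \eqref{eq:gauss}, and then $\eps$ and $M$.

\medskip
\textbf{Step 2: a bound at every point.}
Apply Corollary \ref{cor:mean} at $x$, with radii $\rho^2$ and $1$. It gives
\[
\delta_{\rho^2}(x)+\log\m(B_1(x))\le C+2P_1\delta_\rho(x).
\]
By Bishop--Gromov, $\m(B_1(x))\ge(1+\sd(q,x))^{-N}$. By \eqref{eq:NV} and Corollary \ref{cor:lip}, $P_1\delta_\rho(x)\le D(\rho)+C(1+\sd(q,x))$. Hence
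\begin{equation}\label{eq:iter}
\delta_{\rho^2}(x)\le C(1+\sd(q,x))+2D(\rho)\qquad\text{for all }x\in X .
\end{equation}
We integrate with respect to $\mu$, using \eqref{eq:iter} only on the set $\{\delta_{\rho^2}>M\}$. By \eqref{eq:good},
\[
D(\rho^2)\le C+\tfrac12\max\{D(\rho),0\}.
\]
Since $D\le C$ on $[1/4,1]$, iteration shows that $D\le C$ on $(0,1]$. Now \eqref{eq:iter} gives the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Choose a point of the limit space whose tangent is $\R^k$, and points $q_i\in X$ converging to it. If $r_0>0$ is small and $i$ is large, then the normalized space $(X,\sd/(r_0R_i),q_i)$ is as close to $\R^k$ as we wish. It therefore carries an $\eps$-splitting map on the ball of radius $2L$, see \cite[Proposition 3.9]{BPS}.

Fix such an $r_0$, and apply Proposition \ref{prop:upper} in these spaces with $x=p$ and $\rho=1/(r_0R_i)$. Since $\sd(p,q_i)/R_i$ is bounded, we get
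\[
\m(B_1(p))\le C'R_i^{-k}\,\m(B_{R_i}(p)),
\]
with $C'$ independent of $i$.
\end{proof}

\section{Finite generation and further applications}

\subsection{Proofs of Theorems \ref{thm:base} and \ref{thm:betti}}

We first identify the blow-downs under assumption \eqref{eq:subquad}. The second alternative below is equivalent to sublinear diameter growth, so the proposition also answers \cite[Question 1.3]{NPZ2}.

\begin{proposition}\label{prop:ray}
Let $X$ be a noncompact $\RCD(0,N)$ space satisfying \eqref{eq:subquad}. Then either $X\cong\R\times Y$ with $Y$ compact, or every blow-down is isometric to $([0,\infty),0)$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:dim}, every blow-down has essential dimension $1$. By \cite{KL}, it is isometric to $(\R,0)$ or to $([0,\infty),t)$ for some $t\ge0$. The rest of the argument is known, cf.\ \cite[Lemma 2.14]{CMS}.

Let $e(r)$ be the pointed Gromov--Hausdorff distance between $(\overline B_r(p),\sd/r,p)$ and $([-1,1],0)$. Fix a small $\eps>0$. A blow-down along scales with $e(r)\le\eps$ is a line or has $t\ge3/4$. By compactness, there is $r_0$ such that $r\ge r_0$ and $e(r)\le\eps$ imply $e\le\eps$ on $[r/4,r/2]$.

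Suppose that some blow-down differs from $([0,\infty),0)$. Then $e(r)\le\eps$ for arbitrarily large $r$, and by iteration for all $r\ge r_0$. The set of blow-downs is invariant under scaling, so all of them are lines. Every large sphere then consists of two distant clusters, which persist from one scale to the next. Thus $X$ has two ends, and it splits a line with a compact factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:base}]
Let $\Gamma:=\pi_1(X)$ act on the universal cover $\oX$. If $\Gamma$ is finitely generated and the lower limit in \eqref{eq:subquad} is zero, then \eqref{eq:B} holds by \eqref{eq:count}. So Proposition \ref{prop:split} applies.

It remains to prove finite generation under \eqref{eq:subquad}. We may assume that $X$ is noncompact, and we follow Sormani \cite{Sormani}. Suppose that $\Gamma$ is not finitely generated. Choose inductively $\gamma_i\notin\langle\gamma_1,\dots,\gamma_{i-1}\rangle$ with the least possible displacement $2R_i:=\overline\sd(\op,\gamma_i\op)$. Then $R_i\to\infty$.

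Let $x_i$ be a midpoint of $\op$ and $\gamma_i\op$. Its distance from the orbit $\Gamma\op$ is exactly $R_i$, since otherwise $\gamma_i$ would be a product of two elements of smaller displacement. We project $x_i$ to $X$, apply Proposition \ref{prop:ray}, and lift back. This gives $z_i\in\oX$ with
\[
\overline\sd(x_i,z_i)=R_i+o(R_i),\qquad\overline\sd(z_i,\Gamma\op)=2R_i+o(R_i).
\]
In a blow-down of $\oX$ along the scales $R_i$, the points $\op,\gamma_i\op,x_i,z_i$ converge to points $a,b,x,z$. Here $a\ne b$, and $x$ is a midpoint both of $z,a$ and of $z,b$. This contradicts the fact that geodesics in $\RCD(0,N)$ spaces do not branch \cite{Deng}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
Let $\Gamma<G:=\pi_1(X)$ have growth degree $k\ge N-2$. On the universal cover, $\om(B_r(\op))\le Cr^N\le Cr^{k+2}$ for $r\ge1$. If $\Gamma$ has finite index, then Theorem \ref{thm:cover} applies to $G$.

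Otherwise, for each $j$ and all large $r$, the set $G(r)$ contains $j$ disjoint translates of $\Gamma(r/2)$. Thus $\#G(r)/r^k\to\infty$. By \eqref{eq:count}, $\m(B_r(p))=o(r^2)$, and Theorem \ref{thm:base} applies.
\end{proof}

\subsection{Consequences and examples}

\begin{corollary}\label{cor:mfd}
Let $(M^n,g)$ be a complete Riemannian manifold with $\Ric\ge0$.
\begin{itemize}
\item[i)] If $M$ has volume growth $o(r^2)$ and $\Ric>0$ at one point, then $\pi_1(M)$ is finite.
\item[ii)] If $n\le6$, then every finitely generated subgroup of $\pi_1(M)$ is virtually abelian.
\end{itemize}
\end{corollary}

\begin{proof}
In i) the universal cover contains no line, so the claim follows from Theorem \ref{thm:base}. For ii), a finitely generated nilpotent group that is not virtually abelian has growth degree at least $4$, by the Bass--Guivarc'h formula. Since $4\ge n-2$, Theorem \ref{thm:betti} excludes such a subgroup.
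\end{proof}

\begin{remark}
Item ii) was known for $n\le5$, and for $n=6$ when $\Ric>0$; see the introduction of \cite{NPZ3}. That paper proves virtual abelianness for $n\le11$ under sublinear diameter growth. We do not decide whether this assumption can be dropped for $7\le n\le11$. We also do not know whether finite generation alone persists for volume growth $O(r^2)$.
\end{remark}

The last two examples are variants of Nabonnand's warped products.

\begin{example}\label{ex:half}
Let $N>3$. As for the Grushin half-planes discussed in \cite{NPZ3}, equip $[1,\infty)\times\R$ with the metric $g=dr^2+r^{-2a}dx^2$ and the measure $r^{1+a}\mathrm{vol}_g$, where $a>0$. The boundary is convex. The $N$-Bakry--\'Emery tensor has eigenvalues
\[
0\qquad\text{and}\qquad\frac{1+a}{r^2}\Big(1-a-\frac{1+a}{N-2}\Big).
\]
So the space is $\RCD(0,N)$ for small $a$, by \cite{Han}. It is not flat, hence it contains no line. Its quotient by $x\mapsto x+1$ has fundamental group $\Z$ and quadratic volume growth.

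Now take products with flat tori. For every $k\ge1$ and $N>k+2$, this gives an $\RCD(0,N)$ space with fundamental group $\Z^k$ whose universal cover does not split $\R^k$.
\end{example}

\begin{example}\label{ex:log}
Fix $\eps>0$ and consider $g=dr^2+f^2g_{S^2}+h^2dx^2$ on $\R^3\times\R$. Choose $f$ smooth and odd, with $f'(0)=1$, with $f'>0>f''$ on $(0,\infty)$, and with $f^2=r(\log r)^{1+\eps}$ for large $r$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Set $h:=1+\delta\int_r^\infty\chi f^{-2}$. The eigenvalues of the Ricci tensor are
\[
-\frac{2f''}f-\frac{h''}h,\qquad-\frac{f''}f+\frac{1-f'^2}{f^2}-\frac{f'h'}{fh},\qquad\frac{\delta\chi'}{hf^2}.
\]
For $r\ge1$ we have $-f''/f\ge cr^{-2}$ and $|h''|\le C\delta r^{-2}$. So for small $\delta>0$ all three are nonnegative, and they are positive where $\chi'>0$. Hence the manifold contains no line.

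It has a discrete $\Z$-action and volume growth comparable to $r^3(\log r)^{1+\eps}$. Its product with $\R^{k-1}$ has a discrete $\Z^k$-action that is not split, and volume growth comparable to $r^{k+2}(\log r)^{1+\eps}$.
\end{example}

\begin{thebibliography}{99}
\small

\bibitem{AGS} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).

\bibitem{Anderson} M.~T.~Anderson, \emph{On the topology of complete manifolds of non-negative Ricci curvature}, Topology 29 (1990).

\bibitem{ABS} G.~Antonelli, E.~Bru\`e, D.~Semola, \emph{Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces}, Anal. Geom. Metr. Spaces 7 (2019).

\bibitem{Bamler} R.~H.~Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem{Blachman} N.~M.~Blachman, \emph{The convolution inequality for entropy powers}, IEEE Trans. Inform. Theory 11 (1965).

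\bibitem{BNS} E.~Bru\`e, A.~Naber, D.~Semola, \emph{Fundamental groups and the Milnor conjecture}, Ann. of Math. 201 (2025).

\bibitem{BPS} E.~Bru\`e, E.~Pasqualetto, D.~Semola, \emph{Rectifiability of the reduced boundary for sets of finite perimeter over $\RCD(K,N)$ spaces}, J. Eur. Math. Soc. 25 (2023).

\bibitem{BS} E.~Bru\`e, D.~Semola, \emph{Constancy of the dimension for $\RCD(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. 73 (2020).

\bibitem{CG} J.~Cheeger, D.~Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).

\bibitem{CuMa} A.~Cucinotta, M.~Magnabosco, \emph{On perimeter minimizing sets in manifolds with quadratic volume growth}, J. Reine Angew. Math. 834 (2026).

\bibitem{CMS} A.~Cucinotta, M.~Magnabosco, D.~Semola, \emph{New topological restrictions for spaces with nonnegative Ricci curvature}, arXiv:2601.14231.

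\bibitem{CuMo} A.~Cucinotta, A.~Mondino, \emph{Half space property in $\RCD(K,N)$ spaces}, arXiv:2402.12230.

\bibitem{Deng} Q.~Deng, \emph{H\"older continuity of tangent cones in $\RCD(K,N)$ spaces and applications to nonbranching}, Geom. Topol. 29 (2025).

\bibitem{EKS} M.~Erbar, K.~Kuwada, K.-T.~Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).

\bibitem{Ge} J.~Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.

\bibitem{Gigli13} N.~Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem{Gigli18} N.~Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. 251 (2018).

\bibitem{GMS} N.~Gigli, A.~Mondino, D.~Semola, \emph{On the notion of Laplacian bounds on RCD spaces and applications}, Proc. Amer. Math. Soc. 152 (2024); arXiv:2302.05474.

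\bibitem{Gromov} M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).

\bibitem{Han} B.-X.~Han, \emph{Measure rigidity of synthetic lower Ricci curvature bound on Riemannian manifolds}, Adv. Math. 373 (2020).

\bibitem{HR} E.~Hewitt, K.~A.~Ross, \emph{Abstract harmonic analysis I}, Springer, 1963.

\bibitem{HH} H.~Huang, X.-T.~Huang, \emph{Splitting and slow volume growth for open manifolds with nonnegative Ricci curvature}, arXiv:2510.22708.

\bibitem{JLZ} R.~Jiang, H.~Li, H.~Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).

\bibitem{KKLS} J.~Kinnunen, R.~Korte, A.~Lorent, N.~Shanmugalingam, \emph{Regularity of sets with quasiminimal boundary surfaces in metric spaces}, J. Geom. Anal. 23 (2013).

\bibitem{KL} Y.~Kitabeppu, S.~Lakzian, \emph{Characterization of low dimensional $\RCD^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces 4 (2016).

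\bibitem{Koirala} R.~Koirala, \emph{Volume growth under positive intermediate curvature and a Ricci lower bound}, arXiv:2608.17977.

\bibitem{Krylov} N.~V.~Krylov, \emph{Controlled diffusion processes}, Springer, 1980.

\bibitem{Liu} G.~Liu, \emph{3-manifolds with nonnegative Ricci curvature}, Invent. Math. 193 (2013).

\bibitem{McCann} R.~J.~McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997).

\bibitem{Milnor} J.~Milnor, \emph{A note on curvature and fundamental group}, J. Differential Geom. 2 (1968).

\bibitem{Miranda} M.~Miranda Jr., \emph{Functions of bounded variation on ``good'' metric spaces}, J. Math. Pures Appl. 82 (2003).

\bibitem{MN} A.~Mondino, A.~Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).

\bibitem{MW} A.~Mondino, G.~Wei, \emph{On the universal cover and the fundamental group of an $\RCD^*(K,N)$-space}, J. Reine Angew. Math. 753 (2019).

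\bibitem{Nabonnand} P.~Nabonnand, \emph{Sur les vari\'et\'es riemanniennes compl\`etes \`a courbure de Ricci positive}, C. R. Acad. Sci. Paris 291 (1980).

\bibitem{NPZ1} D.~Navarro, J.~Pan, X.~Zhu, \emph{On the topology of manifolds with nonnegative Ricci curvature and linear volume growth}, arXiv:2410.15488.

\bibitem{NPZ2} D.~Navarro, J.~Pan, X.~Zhu, \emph{Complete manifolds with nonnegative Ricci curvature and slow relative volume growth}, arXiv:2604.14537.

\bibitem{NPZ3} D.~Navarro, J.~Pan, X.~Zhu, \emph{Nonnegative Ricci curvature and virtual abelianness in dimensions less than 12}, arXiv:2606.27724.

\bibitem{Savare} G.~Savar\'e, \emph{Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $\RCD(K,\infty)$ metric measure spaces}, Discrete Contin. Dyn. Syst. 34 (2014).

\bibitem{SY} R.~Schoen, S.-T.~Yau, \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, Ann. of Math. Stud. 102 (1982).

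\bibitem{SV} S.~Schulz, I.~Y.~Violo, \emph{Regularity for quasilinear elliptic equations in metric measure spaces}, preprint (2025).

\bibitem{Sormani} C.~Sormani, \emph{Nonnegative Ricci curvature, small linear diameter growth and finite generation of fundamental groups}, J. Differential Geom. 54 (2000).

\bibitem{Stam} A.~J.~Stam, \emph{Some inequalities satisfied by the quantities of information of Fisher and Shannon}, Information and Control 2 (1959).

\bibitem{Sturm} K.-T.~Sturm, \emph{Analysis on local Dirichlet spaces II}, Osaka J. Math. 32 (1995).

\bibitem{Wang} J.~Wang, \emph{$\RCD^*(K,N)$ spaces are semi-locally simply connected}, J. Reine Angew. Math. 806 (2024).

\bibitem{Wei} G.~Wei, \emph{Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups}, Bull. Amer. Math. Soc. 19 (1988).

\bibitem{WY} N.~Wu, Z.~Yan, \emph{Pr\"ufer $2$-group and Milnor's conjecture on fundamental groups}, arXiv:2608.15505.

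\bibitem{Ye} Z.~Ye, \emph{Volume growth and asymptotic cones of manifolds with nonnegative Ricci curvature}, arXiv:2510.06765.

\end{thebibliography}

\end{document}
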